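\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\cal F}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Gaussian Fluctuations of the Two-dimensional\\ Voter Model Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
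\maketitle

\begin{abstract}
We study the voter model on the triangular lattice, started with 1's in the lower half-plane and 0's in the upper half-plane. At time $t$ the two opinions are known to be mixed over a zone of width $\sqrt t$. We show that the curve which separates them is much more tightly localized. Its height is asymptotically Gaussian, with variance an explicit multiple of $t\log\log t/\log t$, and its correlations in space and time are logarithmic. For the stationary voter model in a convex domain with two frozen boundary arcs, we show that the interface converges to the hyperbolic geodesic, as predicted for the rhombus by Holmes, Mohylevskyy and Newman, and that its fluctuations are Gaussian and proportional to the conformal radius. The main ingredient is a bound of $(\log\log\log t)^3/\sqrt{\log t}$ on the critical window for the percolation of opinions at time $t$.
\end{abstract}

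\section{Introduction}

Let $\T=\Z e_1+\Z e_2$ be the triangular lattice, where $e_1=(1,0)$ and $e_2=(\frac12,\frac{\sqrt3}2)$. The voter model on $\T$ is the Markov process $(\eta_t)_{t\ge0}$ on $\{0,1\}^\T$ in which the voter at $x$ copies the opinion at $y$ at rate $p(y-x)$. Its generator acts on local functions by
\begin{equation}
({\cal L}f)(\eta)=\sum_{x,y\in\T}p(y-x)\big(f(\eta^{x,y})-f(\eta)\big),
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the value at $x$ replaced by $\eta(y)$. We assume that $p(\cdot)$ is an irreducible, finitely supported probability kernel with $p(0)=0$, invariant under the twelve symmetries of $\T$ that fix the origin. Put $\sigma^2:=\sum_x(x\cdot e_1)^2p(x)$, which equals $1/2$ for the nearest-neighbor model. See \cite{L85} for background.

Call a site, and the hexagonal cell around it, {\em open} if its opinion is 1 and {\em closed} otherwise. The edges between open and closed cells form disjoint simple curves, called {\em contours}, each of which is a loop or is bi-infinite. The {\em interface} $\Gamma(\eta)$ is the union of the infinite contours. In Cartesian coordinates, the half-plane initial configuration is
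\begin{equation}\label{half}
\eta_0(x,y)=1_{\{y\le0\}}.
\end{equation}
At time $t$, only finitely many cells on a given vertical line differ from their initial color. The line therefore meets $\Gamma(\eta_t)$ in a non-empty bounded set, and we define
$$
H^-_t(x):=\inf\{y:(x,y)\in\Gamma(\eta_t)\}\qquad\mbox{and}\qquad H^+_t(x):=\sup\{y:(x,y)\in\Gamma(\eta_t)\}.
$$

On $\Z$, the corresponding problem is well understood. Cox and Durrett \cite{CD95} proved that the region where the opinions are mixed has tight length, and Belhaouari, Mountford and Valle \cite{BMV07} reduced the hypothesis to a finite second moment. The region moves as a Brownian motion. This was shown for its endpoints under higher moment conditions in \cite{NRS05,BMSV06}, and for the associated measure-valued process under a second moment by Athreya and Sun \cite{AS11}.

Cox and Durrett also showed that in dimensions two and higher the mixed region, or {\em hybrid zone}, has width $\sqrt t$. The rescaled density of 1's then solves the heat equation, and has no jump from which an interface could be read off. In the plane we still have the curve $\Gamma$, and the question is where it lies within the hybrid zone and how it fluctuates.

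This curve was studied by Holmes, Mohylevskyy and Newman \cite{HMN15}, for the stationary model in a rhombus with two sides frozen at each opinion. They suggested that it may become straight in the scaling limit, by analogy with Nolin's theorem \cite{N08} for independent sites with a density gradient. Godr\`eche and Picco \cite{GP24} supported this conjecture with simulations and scaling arguments. The percolation of opinions has been analyzed at a fixed time by Alves and Baldasso \cite{AB22}, and in equilibrium in higher dimensions by R\'ath and Valesin \cite{RV17}. We know of no published proof that localizes the planar interface on a scale smaller than the hybrid zone.

\medskip
Our main theorem identifies the fluctuations of the interface. Put
$$
a_t:=\sigma\sqrt{\frac{\pi}{2}\cdot\frac{t\log\log t}{\log t}}.
$$

\begin{theorem}\label{T:half}
Let $\eta_0$ be given by {\rm(\ref{half})}, and let $t\to\infty$.
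\begin{enumerate}
\item There is $C<\infty$ such that, with probability tending to $1$,
$$\sup_{|x|\le\sqrt t}|H^\pm_t(x)|\le C\sqrt t\,\frac{\log\log t}{\sqrt{\log t}}.$$
\item Let $t_i\in[t/2,2t]$ and $x_i\in\R$, $1\le i\le k$, depend on $t$ in such a way that the limits
$$
K_{ij}:=\lim_{t\to\infty}\min\Big\{1,\ \frac1{\log\log t}\log_+\frac{t}{|t_i-t_j|+|x_i-x_j|^2}\Big\}
$$
exist, with $K_{ii}=1$. Then $(H^+_{t_i}(x_i)-H^-_{t_i}(x_i))/a_t\to0$ in probability, and $(H^+_{t_i}(x_i)/a_{t_i})_{1\le i\le k}$ converges in law to a centered Gaussian vector with covariance matrix $K$.
\end{enumerate}
\end{theorem}

Thus two heights at distance $\sqrt t(\log t)^{-\beta}$ have limiting correlation $2\beta$, for $0\le\beta\le1/2$. Heights at macroscopically distinct times are asymptotically independent, in contrast to the Brownian motion seen on $\Z$. For independent sites with the same marginals, the width of the interface would be only $t^{2/7+o(1)}$, by the exponent found in \cite{N08}.

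We turn to the setting of \cite{HMN15}. Let $D$ be a bounded convex domain, and take a line through $D$ which meets $\partial D$ at $a$ and $b$. Freeze the sites outside $LD$, with opinion 1 on one side of the dilated line and opinion 0 on the other. The voter model in $LD$ has a unique stationary law. Let $\Gamma_L$ be the part in $\overline D$ of $L^{-1}\Gamma(\eta)$ under this law. Let $\gamma$ be the hyperbolic geodesic of $D$ from $a$ to $b$, including its endpoints, and let ${\rm crad}(z)$ be the conformal radius of $D$ seen from $z$.

\begin{theorem}\label{T:chord}
Let $L\to\infty$.
\begin{enumerate}
\item $\Gamma_L\to\gamma$ in probability, in the Hausdorff metric.
\item Let $I\subset D$ be a closed segment which meets $\gamma$ only at its midpoint $z$, and is normal to $\gamma$ there. Let $Y^-_L$ and $Y_L^+$ be the smallest and largest signed distances from $z$ of the points of $I\cap\Gamma_L$. Then
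$$
\sqrt{\frac{2\log L}{\log\log L}}\,(Y^-_L,Y^+_L)\Longrightarrow\frac\pi4\,{\rm crad}(z)\,(Z,Z),
$$
where $Z$ is a standard normal variable.
\end{enumerate}
\end{theorem}

In the rhombus, $\gamma$ is the diagonal, so part (i) proves the straight line conjecture. The limit in (ii) does not depend on $p(\cdot)$.

Both theorems come from a nearly optimal estimate on the percolation of opinions. Let $\mu_{\alpha,t}$ be the law of $\eta_t$ when $\eta_0$ is i.i.d.\ Bernoulli$(\alpha)$. Let $\La(z,r):=z+\{x_1e_1+x_2e_2:|x_1|,|x_2|\le r\}$, and let $A(z,r)$ be the event that an open path joins $\La(z,r)$ to the boundary of $\La(z,2r)$. Self-duality gives $\mu_{1/2,t}(A(0,r))\ge1/2$ for all $t$ and all integers $r\geq1$.

\begin{theorem}\label{T:window}
If $\alpha_t=\frac12-(\log\log\log t)^3/\sqrt{\log t}$, then $\mu_{\alpha_t,t}(A(0,r))\to0$ as $t\to\infty$, uniformly in $r\ge\sqrt t(\log\log t)^2$.
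\end{theorem}

The local density of the planar voter model evolves as a Wright--Fisher diffusion in the logarithm of the scale, as found by Cox and Griffeath \cite{CG86}. Over a short range of scales it resembles a Gaussian free field of amplitude $1/\sqrt{\log t}$, and the level lines of that field \cite{SS09} were our guide. This picture suggests that the factor $(\log\log\log t)^3$ can be replaced by any factor tending to infinity. It also suggests that $\sqrt{\log t/t}\,H_t^\pm(\sqrt t\,\cdot)$ converges as a random distribution to a log-correlated field. We do not prove either statement. The lattice $\T$ enters through self-duality, and we make no claim about site percolation on $\Z^2$.

\section{Proof}

Let $P_t$ and $p_t(\cdot,\cdot)$ be the semigroup and the transition kernel of the rate one random walk with increments $p(\cdot)$. Let $\F_t$ be the natural filtration, and define
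$$
u_T(z):=\E[\eta_T(z)],\qquad V_{T,\theta}(z):=P_\theta\eta_{T-\theta}(z)=\E[\eta_T(z)\,|\,\F_{T-\theta}].
$$
We call $V_{T,\theta}$ the {\em local density} at scale $\sqrt\theta$. Theorems \ref{T:half} and \ref{T:chord} reduce to two statements: (1) the local density has Gaussian fluctuations of order $\sqrt{\log(T/\theta)/\log T}$; (2) long contours avoid the places where it differs from $1/2$ by much more than $1/\sqrt{\log T}$. We prove (1) in Section \ref{S:dens} and (2) in Sections \ref{S:comp}--\ref{S:window}, and combine them in Sections \ref{S:fluct} and \ref{S:chord}.

\begin{remark}{\rm
The difficulty lies in (2). The model is self-dual at density $1/2$, but it has no spatial Markov property, and its correlations decay only logarithmically. We start from a small density at which the model is subcritical, and raise this density in many small steps. In each step we dominate the process by a critical model with a shorter range of dependence. All crossings of that model can be cut at a bounded number of places, and these places are independent of the local density. At any given place, the local density is very likely to dip, at some intermediate scale, to a value already known to be subcritical. This cuts the crossings.
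}\end{remark}

Throughout, $n$ is a large parameter, which plays the role of $\log t$. The times $s,\tau,\theta,T$ lie in $[e^{n/2},e^{2n}]$, and $o(1)$ refers to $n\to\infty$. Constants $c,C>0$ may change from line to line. Points are rounded to sites and radii to integers when necessary. Unless stated otherwise, $\eta_0$ is either deterministic or i.i.d.\ Bernoulli.

In the graphical construction, $\eta_T(x)$ is the initial opinion at the end of the {\em lineage} of $(x,T)$, and the lineages are coalescing random walks running backwards in time. We use the following standard random walk estimates (see e.g.\ \cite{LL10}). We have $p_a(0,0)\sim c_p/a$ for some $c_p>0$, $p_a(x,y)\le C/(1+a+|x-y|^2)$, and
\begin{equation}\label{lip}
\sum_y|p_a(x,y)-p_{a'}(x',y)|\le C\Big(\frac{|x-x'|}{\sqrt a}+\frac{a'-a}{a}\Big),\qquad 1\le a\le a'.
\end{equation}
The mean range of a walk up to time $a$ is at most $Ca/\log a$. If $\chi(a)$ is the probability that two independent walks, started at a $p(\cdot)$-distributed displacement, do not meet by time $a$, then $\chi(a)\sim1/(c_p\log a)$.

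Let $\xi_\tau$ be the set of sites occupied after time $\tau$ by the lineages of all sites. Then
\begin{equation}\label{dens}
\P(x\in\xi_\tau)\le\frac{C\log\tau}\tau,\qquad \P(x,y\in\xi_\tau)\le\P(x\in\xi_\tau)\P(y\in\xi_\tau)\quad(x\ne y).
\end{equation}
The second bound is \cite[Lemma 1]{A81}. The first is due to Bramson and Griffeath \cite{BG80}, and its proof does not depend on the lattice. At density $\varrho$, a positive fraction of the lineages can be paired at distance $O(\varrho^{-1/2})$. Each pair meets within time $1/\varrho$ with probability at least $c/\log(2/\varrho)$, so the density halves in time $O(\varrho^{-1}\log(2/\varrho))$.

\subsection{Local densities}\label{S:dens}

\begin{lemma}\label{L:exit}
Let $2\le N\le n$ and $R\ge\sqrt\tau$. The probability that some lineage from $\La(z,R)$ moves farther than $N\sqrt\tau$ within time $2\tau$ is at most $CR^2\tau^{-1}n^3e^{-cN^2}$.
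\end{lemma}

\pf Outside an event of probability $CR^2e^{-cn^2}$, no lineage moves farther than $\sqrt\tau$ by time $\tau/n^2$. By (\ref{dens}), the mean number of lineages then left near $\La(z,R)$ is at most $CR^2n^3/\tau$. Each moves a further $(N-1)\sqrt\tau$ with probability at most $Ce^{-cN^2}$. \qed

Given a walk $X$ and a time interval $I$, let $G_I(y)$ be the conditional probability, given $X$, that an independent walk from $y$ meets $X$ at some time in $I$.

\begin{lemma}\label{L:hit}
For $a\in[e^{n/3},e^{2n}]$, we have $\P(\sup_yG_{[a,2a]}(y)>C/n)\le\exp(-a^{1/3})$. Moreover,
\begin{equation}\label{l2}
\E\sum_yG_{[0,s]}(y)^2\le Cs/n^2.
\end{equation}
\end{lemma}

\pf Cut $[a,2a]$ into $k=\lceil\sqrt a\rceil$ intervals of length $b=a/k$. Let $Y$ be an independent walk, and let $R_j$ be the conditional mean, given $X$, of the range of $X-Y$ during the $j$-th interval. Summing over the position of the second walk at the start of each interval gives $G_{[a,2a]}(y)\le Ca^{-1}\sum_jR_j$. The variables $R_j/b$ are i.i.d.\ with mean at most $C/n$. They have uniformly bounded exponential moments, because $R_j$ is at most $1+b$ plus the number of jumps of $X$ in the interval. Bernstein's inequality gives the first claim, with the bound $e^{-ck/n^2}$.

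Next, $\sum_yG_I(y)$ is the conditional mean range of $X-Y$ during $I$. Together with the first claim, this gives $\E\sum_yG_{[a,2a]}(y)^2\le Ca/n^2$. Also $\E\sum_yG_{[0,s/n^2]}(y)^2\le Cs/n^2$, since $G\le1$. Cover $[s/n^2,s]$ by dyadic intervals and apply Minkowski's inequality to get (\ref{l2}). \qed

\begin{lemma}\label{L:conc}
Let $s\le T$, $V:=V_{T,s}(z)$ and $\kappa:=(1+\log(T/s))/n$. For $y\ge0$,
$$
\P(|V-\E V|\ge y)\le Ce^{-cy^2/\kappa},\qquad\mbox{and hence}\qquad \E(V-\E V-y)_+^2\le C\kappa e^{-cy^2/\kappa}.
$$
The same holds for $V=P_s\eta_{T-s}(z)$ if $\eta_0$ is deterministic and some sites are frozen.
\end{lemma}

\pf Put $u=\E V$. Then $\E V^k$ is the probability that $k$ walks from $z$, which are independent up to time $s$ and are lineages from then on, all find opinion 1. Construct them from independent walks $X^1,\dots,X^k$, letting the $i$-th follow $X^i$ until it meets an earlier one during $[s,T]$. If $X^i$ meets no $X^j$ with $j<i$ during $[s,T]$, then the $i$-th opinion is the one found by $X^i$ alone, in an independent copy of $\eta_0$. This remains true if lineages are stopped at frozen sites.

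By Lemma \ref{L:hit}, each $X^j$ satisfies $\sup_{y'}G_{[s,T]}(y')\le\kappa':=C\kappa$ outside an event of probability $Cn\exp(-s^{1/3})$. Conditioning on the walks one after another gives
$$
\E V^k\le(u+k\kappa')^k+Ckn\exp(-s^{1/3}).
$$
We may assume that $y\ge2\kappa'\ge 2/n$ and $u+y\le1$. Markov's inequality with $k=\lfloor y/(2\kappa')\rfloor\le n$ gives $\P(V\ge u+y)\le(1-y/2)^k+e^{-n}\le Ce^{-cy^2/\kappa}$. For the lower tail, exchange the opinions. \qed

Let $J(y,\eta):=\sum_xp(x)1_{\{\eta(y+x)\ne\eta(y)\}}$ be the flip rate at $y$. By duality, $\E J(y,\eta_r)\le\chi(r)$. For a rapidly decaying $\phi$, the process $M_r=\sum_yP_{T-r}\phi(y)\eta_r(y)$, $r\le T$, is a martingale with predictable bracket
\begin{equation}\label{bracket}
\langle M\rangle_r=\int_0^r\sum_y(P_{T-v}\phi(y))^2J(y,\eta_v)\,{\rm d}v.
\end{equation}

\begin{lemma}\label{L:grad}
If $|z-z'|\le R$ and $0\le b\le R^2\le\theta\le T$, then
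$$\Var\big(V_{T+b,\theta+b}(z')-V_{T,\theta}(z)\big)\le CR^2/(\theta n).$$
\end{lemma}

\pf Take $\phi=p_{\theta+b}(z',\cdot)-p_\theta(z,\cdot)$. Parseval's identity gives $\|P_a\phi\|_2^2\le CR^2/(\theta+a)^2$. In (\ref{bracket}), with terminal time $T-\theta$, the times $v\ge\sqrt\theta$ have $\chi(v)\le C/n$ and contribute at most $CR^2/(\theta n)$ to the mean. The earlier times and the variance of $M_0$ contribute at most $CR^2\theta^{-3/2}$. \qed

The next lemma is the Gaussian regime of the picture in \cite{CG86}.

\begin{lemma}\label{L:clt}
Let $t=e^n$, and let $m\to\infty$ with $m=o(n)$. The initial state and the sites may depend on $n$.
\begin{enumerate}
\item If $u_t(z)\to u$, then $\sqrt{n/m}\,(V_{t,te^{-mv}}(z)-u_t(z))_{v\in[0,1]}$ converges weakly in the Skorohod topology to $\sqrt{u(1-u)}$ times a standard Brownian motion.
\item Let $t_i\in[t/2,2t]$, $u_{t_i}(z_i)\to u$, $\theta_i\ge te^{-m}$ and $\log(t/\theta_i)\sim m$. Suppose that
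$$\min\big\{1,\ m^{-1}\log_+\big(t/(|t_i-t_j|+|z_i-z_j|^2)\big)\big\}\to K_{ij}.$$
Then $\sqrt{n/m}\,(V_{t_i,\theta_i}(z_i)-u_{t_i}(z_i))_i$ converges in law to a centered Gaussian vector with covariance $u(1-u)K$.
\end{enumerate}
\end{lemma}

\pf Let $M^i_r=P_{t_i-r}\eta_r(z_i)$. Up to time $t_i-te^{-m}$, its jumps are at most $Ce^m/t$, and $\Var(M^i_0)\le C/t$. Martingales with uniformly vanishing jumps are asymptotically Gaussian when their predictable brackets converge in probability to deterministic limits, both as processes and at the terminal time \cite[Section VIII.3]{JS03}. It therefore suffices to show that, for $0\le r\le\min(t_i,t_j)-te^{-m}$,
\begin{equation}\label{br2}
\langle M^i,M^j\rangle_r=\frac{u(1-u)}n\log_+\frac t{t_i+t_j-2r+|z_i-z_j|^2}+o(m/n)\quad\mbox{in }L^1.
\end{equation}

Say $t_i\le t_j$, and put $a=t_i-v$ and $a'=t_j-v$. The derivative of the bracket at time $v$ is $\sum_yp_a(z_i,y)p_{a'}(z_j,y)J(y,\eta_v)$. The times $v\le t/4$ contribute $O(1/n)$ in mean. For the later times we claim that, uniformly in $0\le\pi\le p_a(z_i,\cdot)$,
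\begin{equation}\label{repl}
\E\Big|\sum_y\pi(y)\big(J(y,\eta_v)-2\chi(t)u(1-u)\big)\Big|\le\frac Cn\Big(\sqrt{a/t}+o(1)\Big).
\end{equation}
Since $p_{a'}\le C/a$, this allows us to replace $J$ by $2\chi(t)u(1-u)$ in the bracket, with total error $o(m/n)$. Then (\ref{br2}) follows from $\chi(t)\sim1/(c_pn)$ and
$$
\int_0^rp_{t_i+t_j-2v}(z_i,z_j)\,{\rm d}v=\Big(\frac{c_p}2+o(1)\Big)\log_+\frac t{t_i+t_j-2r+|z_i-z_j|^2}+O(1).
$$

To prove (\ref{repl}), put $b=an^{-10}$ and condition on $\F_{v-b}$. Flip rates at distance more than $n\sqrt b$ have conditional covariance at most $Ce^{-cn^2}$. The conditional variance of $\sum\pi J$ is thus at most $Cn^2b/a=Cn^{-8}$.

For the conditional mean, let $X,X'$ be independent walks from $y$ and from a $p(\cdot)$-distributed neighbor of $y$. Put $w=P_{b/2}\eta_{v-b}$. Ignoring meetings during $[b/2,b]$ costs at most $\chi(b/2)-\chi(b)=o(1/n)$. Up to this error, $\E[J(y,\eta_v)|\F_{v-b}]$ is the average over $X,X'$ of
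$$
1_{\{\mbox{\scriptsize no meeting by time }b/2\}}\big(w(X_{b/2})+w(X'_{b/2})-2w(X_{b/2})w(X'_{b/2})\big).
$$
The walks are independent of $w$, and stay within $n\sqrt b$ of $y$ outside an event of probability $Ce^{-cn^2}$. For $|x-y|\le n\sqrt b$, Lemma \ref{L:conc} and (\ref{lip}) give
$$\E|w(x)-u|\le o(1)+C|y-z_i|/\sqrt t+Ca/t.$$
Since $\chi(b/2)\sim\chi(t)$, summing against $\pi$ proves (\ref{repl}). \qed

\subsection{Comparison with a Bernoulli initial state}\label{S:comp}

For Theorem \ref{T:window} we must compare with $\mu_{\alpha,\tau}$ while giving up very few scales. In the next lemma, the ratio $\tau/s$ need only be large compared with the area in units of $\tau$.

\begin{lemma}\label{L:comp}
Let $\eta_0=\zeta$ be deterministic, $s\le\tau$, and $0<\alpha\le1/2$. Let $A$ be an increasing event that depends on a finite set $\La$, and let $\eps$ be the probability that some lineage from $\La$ is outside a finite set $\La'$ after time $\tau$. Then
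$$
\P(\eta_{\tau+s}\in A)\le\mu_{\alpha,\tau}(A)+\eps+\frac C{\sqrt\alpha}\Big(\frac{|\La'|s}{\tau^2}+\frac n\tau\sum_{y\in\La'}(P_s\zeta(y)-\alpha)_+^2\Big)^{1/2}.
$$
\end{lemma}

\pf Condition on the graphical construction during $[s,s+\tau]$. Let $x_1,\dots,x_k$ be the sites of $\La'$ occupied at time $s$ by the lineages from time $s+\tau$. Put $o_i=\eta_s(x_i)$, whose mean is $u_i=P_s\zeta(x_i)$. Let $\tilde o_i=\max(o_i,\beta_i)$, where the $\beta_i$ are independent Bernoulli variables chosen so that $\E\tilde o_i=\max(u_i,\alpha)$. Since $A$ is increasing, it suffices to bound the total variation distance between $(\tilde o_i)$ and an i.i.d.\ Bernoulli$(\alpha)$ sequence.

Construct the lineages of $x_1,\dots,x_k$ in order from independent walks $X^1,\dots,X^k$, and put ${\cal G}_j=\sigma(X^1,\dots,X^j)$. Given ${\cal G}_j$ with $j<i$, the $i$-th lineage has the law of a fresh walk from $x_i$ which follows the first of the lineages $1,\dots,j$ that it meets. Use the same fresh walk for $j-1$ and for $j$. The outcomes agree unless this walk meets $X^j$, so
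$$
\big|\E[o_i|{\cal G}_j]-\E[o_i|{\cal G}_{j-1}]\big|\le\P(\mbox{the fresh walk meets $X^j$ by time $s$}\,|\,X^j).
$$
The second moment of the right side is $Q(x_i-x_j)$, where $Q(x):=\E G_{[0,s]}(x)^2$ for $X_0=0$. By orthogonality of martingale increments, $q_i:=\P(\tilde o_i=1|{\cal G}_{i-1},\beta_1,\dots,\beta_{i-1})$ satisfies
$$
\E(q_i-\alpha)^2\le\sum_{j<i}Q(x_i-x_j)+(u_i-\alpha)_+^2.
$$
The relative entropy of Bernoulli$(q)$ with respect to Bernoulli$(\alpha)$ is at most $2(q-\alpha)^2/\alpha$. By the chain rule and convexity, the relative entropy of $(\tilde o_i)$ is at most $2\alpha^{-1}\sum_i\E(q_i-\alpha)^2$. Average over the $x_i$ using (\ref{dens}) and (\ref{l2}), and apply Pinsker's and Jensen's inequalities. \qed

\subsection{Crossing probabilities}\label{S:rsw}

In this subsection we use lattice coordinates $x=x_1e_1+x_2e_2$, and put $x_3=-x_1-x_2$. The symmetries of $\T$ fixing $0$ permute $x_1,x_2,x_3$ and may reverse all three signs. The graph distance is $\|x\|=\max_i|x_i|$, with balls $B(z,m)$.

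We need the Russo--Seymour--Welsh theorem of K\"ohler-Schindler and Tassion \cite{KST23}. It is stated there for $\Z^2$, with the remark that it extends to other lattices. Since $\T$ has no quarter turn, we include a proof. The induction on scales is theirs, and only the geometry is different.

\begin{proposition}\label{P:rsw}
For each $k\ge1$ there is an increasing homeomorphism $\psi_k$ of $[0,1]$ with the following property. Let $\P$ be a positively associated law on $\{0,1\}^\T$, invariant under the symmetries of $\T$, and put
$$a:=\inf_{r\ge0}\P([0,r]^2\mbox{ has an open left-right crossing}).$$
Then for every $r\ge1$, $[0,kr]\times[0,r]$ has an open left-right crossing with probability at least $\psi_k(a)$.
\end{proposition}

\pf Write $X\succeq Y$ if $X\ge\psi(Y)$ for a universal increasing homeomorphism $\psi$. We use positive association for intersections. For unions we use the square root trick: if a union of $j$ increasing events has probability $Y$, then one of them has probability at least $1-(1-Y)^{1/j}$.

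Let $b(r)$ be the probability of an open left-right crossing of $[0,\lceil1.001r\rceil]\times[0,r]$. Gluing translates of this crossing with vertical crossings of rhombi shows that, for fixed $k$, a long crossing of $[0,kr]\times[0,r]$ has probability $\succeq b(r)$. So it suffices to prove $b(r)\succeq a$. It also follows that $b(r')\succeq b(r)$ for $r\le r'\le Cr$, and that an open circuit around $\La(0,r)$ in $\La(0,2r)$ has probability $\succeq b(r)$.

Let $W(r,m)$ be the event that an open path in the strip $|x_2|\le r$ joins $B(0,m)$ to $\{x_1\ge1.02r\}$, and let $q(r,m)$ be its probability. Joining $W(r,m)$ to its image under $x\mapsto-x$ by a circuit gives
\begin{equation}\label{close}
b(2r)\succeq\min\{q(r,m),b(m)\},\qquad r\ge3m.
\end{equation}
From now on $m$ and $r$ exceed a large absolute constant $m_0$.

{\em Step 1: a geometric fact.} Let $K$ be an open path of large diameter $D$ for $\|\cdot\|$. We claim that $K$ contains a site $v$ with the following property.
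\begin{itemize}
\item[{\bf(G)}] If $\|z-v\|\le D/1000$ and $K$ meets $B(z,m)$, then an image of $W(r',m)$ under a symmetry taking $0$ to $z$ occurs, where $r'\in[D/3,D]$ is a multiple of $\lfloor D/1000\rfloor$.
\end{itemize}
Let $w_i$ be the length of the range of $x_i$ on $K$, and let $d_i(v)$ be $v_i$ minus the midpoint of that range. Then
$$r_i(v):=\max_{x\in K}|x_i-v_i|=w_i/2+|d_i(v)|,$$
and $\sum_id_i(v)$ does not depend on $v$.

Suppose that $\max_ir_i(v)<1.05\min_ir_i(v)$ for all $v\in K$, and let $w=w_j$ be the smallest width. At a site with $|d_j|\le1/2$ we find that $w$ is large, that $w_i\le1.06w$ and that $|d_i|\le0.03w$ for all $i$. Hence $|\sum d_i|\le0.09w$. At a site with $|d_j|=w/2$ we find that all $|d_i|$ lie in $[0.42w,0.55w]$. Hence $|\sum d_i|\ge0.29w$, a contradiction.

So for some $v$ and $j$, the largest $r_i(v)$, which lies in $[D/2,D]$, is at least $1.05r_j(v)$. Choose $r'$ between $r_i/1.05+D/1000$ and $r_i/1.05+D/500$. Then $K$ lies in $|x_j-z_j|\le r'$ and reaches $|x_i-z_i|\ge r_i-D/1000\ge1.02r'$. This proves (G).

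A crossing of $[0,D]^2$ contains a path $K$ of diameter $D$. Take $D=10^4m$, and $z\in m\T$ with $\|z-v\|\le m$. There are boundedly many choices in (G), so
\begin{equation}\label{start}
q(r,m)\ge\psi(a)\quad\mbox{for some }r\in[10^4m/3,10^4m].
\end{equation}

{\em Step 2: going up in scale.} We show that there are universal $\psi,\psi'$ such that, for $r\ge m$,
\begin{equation}\label{alt}
\begin{array}{ll}
\mbox{either}&q(r',m)\ge\psi(a)\ \mbox{ for some }r'\in[2r,10^4r],\\[2pt]
\mbox{or}&b(r'')\ge\psi'(\min\{a,q(r,m)\})\ \mbox{ for some }r''\in[r,2r].
\end{array}
\end{equation}
We may use the same $\psi$ in (\ref{start}) and (\ref{alt}).

Take $D=10^4r$, and $K,v$ as above. Follow $K$ from $v$ to the boundary of $\La(v,4r)$. This piece contains a path $\pi$ that crosses, and stays in, a strip $|x_i-jr|\le r$ with $i\in\{1,2\}$ and $j\in\Z$. Say $i=2$. Let $2\lambda$ be the length of the range of $x_1$ on $\pi$. Let $z=(z_1,jr)$, where $z_1$ is a multiple of $\lfloor r/1000\rfloor$ within $r/1000$ of the midpoint of that range. Then $\|z-v\|\le9r$, and there are boundedly many possible $z$. One of the following holds.
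\begin{itemize}
\item[(a)] $|\lambda-r|\ge0.0025r$. Then $\pi$ crosses a parallelogram centered at $z$ in the long direction, which realizes an image of the event in $b(2r)$ or in $b(2\lfloor0.9985r\rfloor)$.
\item[(b)] $\pi$ meets $B(z,m)$. Then (G) applies.
\item[(c)] An open path crosses the strip within it and avoids $B(z,m)$, and the range of $x_1-z_1$ on this path contains $[-0.996r,0.996r]$ and is contained in $[-1.004r,1.004r]$.
\end{itemize}
We have covered an event of probability at least $a$ by boundedly many increasing events. One of them has probability $\succeq a$, and in cases (a) and (b) we obtain (\ref{alt}).

In case (c), intersect the event with $z+W(r,m)$ and its reflection in $z$. These two paths and $B(z,m)$ form a connected set in the strip, reaching $x_1=z_1\pm1.02r$. The path in (c) meets this set but not the ball, so it meets one of the two paths. Their union crosses, horizontally within the strip, one of two fixed intervals of length at least $2.016r$. Hence $b(2r)\succeq\min\{a,q(r,m)\}$, and (\ref{alt}) holds.

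{\em Step 3: conclusion.} A site is open with probability at least $a$, so $b(r)\ge a^{2r+2}$. This handles bounded scales. Put
$$\beta=\min\{a^{2m_0+2},\psi'(\min\{a,\psi(a)\})\}.$$
Given a large $R$, put $R_1=R/(2\cdot10^4)$, and let $m$ be the largest integer in $[m_0,R_1]$ with $b(m)\ge\beta$. Start from (\ref{start}) and apply (\ref{alt}) as long as $2r\le R_1$. The second alternative would contradict the maximality of $m$. We end with $r\in(R_1/2,R/2]$ such that $r\geq 3m$ and $q(r,m)\ge\psi(a)$. By (\ref{close}), $b(R)\succeq b(2r)\succeq a$. \qed

The measures $\mu_{\alpha,\tau}$ are positively associated, because an attractive spin system preserves this property (Harris' theorem, \cite[Theorem II.2.14]{L85}). So Proposition \ref{P:rsw} applies to their open sites and to their closed sites. Recall also that a rhombus has an open left-right crossing if and only if it has no closed top-bottom crossing.

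\begin{lemma}\label{L:base}
$\sup_{\tau,r}\mu_{\alpha,\tau}(A(0,r))\to0$ as $\alpha\to0$.
\end{lemma}

\pf By monotonicity we may take $\alpha=1/k$. Give the sites i.i.d.\ uniform types in $\{1,\dots,k\}$ and run the voter model. Each type has law $\mu_{\alpha,\tau}$, and at most one type can cross a given rhombus in both directions. By positive association, an open left-right crossing has probability at most $k^{-1/2}$. Proposition \ref{P:rsw} for the closed sites now shows that a closed circuit blocks $A(0,r)$ with probability tending to $1$, uniformly in $\tau$ and $r$. \qed

The next lemma says that critical crossings can be cut at a bounded number of places. For independent percolation this is a familiar fact (see e.g.\ \cite{KZ97}).

\begin{lemma}\label{L:cut}
Let $\log n\le N\le n$, $r=N\sqrt\tau$ and $r\le L\le e^N\sqrt\tau$. Given $\eps>0$, there is $M=M(\eps)$ such that the following holds for large $n$. One can construct $\omega$ with law $\mu_{1/2,\tau}$, together with a random set $S$ of at most $M$ sites in $\La(0,2L)$, so that with probability at least $1-\eps$, every open path realizing $A(0,L)$ meets $\bigcup_{y\in S}\La(y,r)$.
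\end{lemma}

\pf Let $\omega'(y)=\omega(y)$ if the lineage of $y$ stays in $\La(y,r/3)$, and $\omega'(y)=0$ otherwise. By Lemma \ref{L:exit}, $\omega'=\omega$ on $\La(0,2L)$ with probability $1-o(1)$. Under $\omega'$, sets at distance at least $r$ in the norm $\max(|x_1|,|x_2|)$ are independent. We use this norm and the configuration $\omega'$ below.

A path realizing $A(0,L)$ crosses one of four $4L\times L$ parallelograms in the short direction. It suffices to treat one of them, say $R=[-2L,2L]\times[L,2L]$. By self-duality and Proposition \ref{P:rsw}, $R$ has a closed left-right crossing with probability at least $c$.

Let $D_0$ be the left side of $R$. Let $D_k^+$ be the set of sites of $R$ within distance $r$ of $D_k$. Let $D_{k+1}$ be the union of $D_k^+$ and the closed clusters of $R$ that meet it or are adjacent to it. The event $\{D_k=D\}$ depends only on $D$ and its neighbors. On this event, $D_{k+1}$ meets the right side if $D^+$ does, or if a closed path in $R\setminus D^+$ joins the right side to a neighbor of $D^+$. This last event is independent of $\{D_k=D\}$, and one of the two alternatives holds whenever $R$ has a closed left-right crossing.

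Hence $D_k$ meets the right side with probability at least $1-(1-c)^k$. In that case, tracing the construction backwards gives a connected set that joins the two sides and consists of closed paths and at most $k$ sets $\La(y,r)\cap R$. An open top-bottom crossing must meet one of the latter. \qed

\subsection{The critical window}\label{S:window}

Put $\ell=\ell(\tau):=\sqrt\tau\log n$. For the voter model run for a time at most $2\tau$, call $z\in\ell\T$ {\em bad} if $A(z,\ell)$ occurs, or if some lineage from $\La(z,2\ell)$ leaves $\La(z,4\ell)$. This depends only on the initial opinions and the updates in $\La(z,4\ell)$. A long open path gives a chain of neighboring bad points. By the Peierls argument, there is an absolute constant $\eps_0>0$ such that, for $r\ge10\ell$,
\begin{equation}\label{peierls}
\P(z\mbox{ is bad})\le2\eps_0\ \mbox{ for all }z\in\La(z_0,2r+\ell)\quad\Longrightarrow\quad\P(A(z_0,r))\le Ce^{-cr/\ell}.
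\end{equation}
We say that $(\alpha,\tau)$ is {\em subcritical} if $\mu_{\alpha,\tau}(A(0,\ell(\tau)))\le\eps_0$. By Lemma \ref{L:base} we can fix $\alpha_0\in(0,1/4)$ such that $(\alpha_0,\tau)$ is always subcritical. From now on $\alpha\in[\alpha_0,1/2]$, and constants may depend on $\alpha_0$.

Let $\log n\le N\le n$ and $\tau\in[e^{3n/4},e^n]$. Put
$$
s=N^{-3}\tau,\qquad\rho=N^3\sqrt\tau,\qquad\theta=N^{16}\tau,
$$
and define the low density event
$$
E_T(z,\tau,\alpha):=\Big\{\sum_{y\in\La(z,3\rho)}(V_{T-\tau,s}(y)-\alpha)_+^2\le\frac\tau{nN}\Big\}\in\F_{T-\tau-s}.
$$

\begin{lemma}\label{L:low}
There is $C_1$ such that the following hold for large $n$.
\begin{enumerate}
\item If $(\alpha,\tau)$ is subcritical and $T\ge\tau+s$, then $\P(E_T(z,\tau,\alpha),\ \eta_T\in A(z,\rho))\le e^{-3N}$.
\item Let $T\ge\theta$ and $z'\in\La(z,\rho)$. If $\eta_0$ is Bernoulli, or if $\rho^2\le T/n$, then
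$$\P\big(V_{T,\theta}(z')\le\alpha-C_1\log N/\sqrt n,\ E_T(z,\tau,\alpha)^c\big)\le CN^{-3}.$$
\end{enumerate}
\end{lemma}

\pf (i) Condition on $\eta_{T-\tau-s}$, and suppose that $E_T$ holds. Apply Lemma \ref{L:comp} to each $y\in\ell\T\cap\La(z,2\rho+\ell)$, with $\La'=\La(y,4\ell)$. Together with Lemma \ref{L:exit}, it shows that $y$ is bad with probability at most
$$\eps_0+o(1)+C\big((\log n)^2N^{-3}+N^{-1}\big)^{1/2}\le2\eps_0.$$
Since $\rho/\ell\ge N^2$, the claim follows from (\ref{peierls}).

(ii) For $y\in\La(z,3\rho)$, put $U=V_{T-\tau,s}(y)$, $W=V_{T-\tau,\theta-\tau}(y)=\E[U|\F_{T-\theta}]$ and $V=V_{T,\theta}(z')$. Apply Lemma \ref{L:conc} conditionally on $\F_{T-\theta}$, with $\kappa\le20\log N/n$. For large $C_1$, this gives
$$\E\big(U-W-\tfrac12C_1\log N/\sqrt n\big)_+^2\le N^{-10}/n.$$
Lemma \ref{L:grad} gives $\Var(W-V)\le CN^{-10}/n$. The mean of $W-V$ is zero in the Bernoulli case, and is $O(1/\sqrt n)$ in the other case by (\ref{lip}). So when $V\le\alpha-C_1\log N/\sqrt n$, we have
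$$
(U-\alpha)_+\le\big(U-W-\tfrac12C_1\log N/\sqrt n\big)_++|W-V-\E(W-V)|.
$$
Square, sum over the $O(N^6\tau)$ sites $y$, and use Markov's inequality. \qed

\begin{proposition}\label{P:main}
Put $g_*:=(\log\log n)^3$ and $\alpha_*:=\frac12-g_*/\sqrt n$. For large $n$, the pair $(\alpha_*,\tau)$ is subcritical for all $\tau\in[e^{4n/5},e^n]$.
\end{proposition}

\pf We find $c_1,\delta\in(0,1)$ such that the following holds for large $n$.
\begin{itemize}
\item[{\bf(S)}] Let $\alpha=\frac12-g/\sqrt n\ge\alpha_0$ with $g\ge g_*$, let $m=\lfloor c_1g\rfloor$, and let $t_*\in[e^{3n/4},e^{4n/5}]$. Suppose that $(\alpha,\tau)$ is subcritical for all $\tau\in[t_*,e^n]$. Then, with $\alpha':=\alpha+\delta\sqrt{m/n}$, the pair $(\alpha',T)$ is subcritical for all $T\in[t_*e^{2m},e^n]$.
\end{itemize}
This suffices. Start from $\alpha_0$ and $t_*=e^{3n/4}$, and iterate until $g<g_*$. Each step lowers $g$ by $\delta\sqrt m$ and raises $\log t_*$ by $2m\le2n^{1/4}\sqrt m$. The total increase of $\log t_*$ is $O(n^{3/4})$, which is less than $n/20$. Monotonicity in $\alpha$ then gives the proposition.

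To prove (S), let $\eta_0$ be Bernoulli$(\alpha')$, and put $L=\ell(T)$ and $N=g+\log n$. All $o(1)$ terms below are uniform in $g$, $t_*$ and $T$. The choice of $g_*$ ensures that
\begin{equation}\label{logN}
\log N=o(\sqrt m).
\end{equation}

{\em Step 1: a set that crossings avoid.} For $1\le j\le m$, put
$$\theta_j=Te^{-j},\qquad\tau_j=N^{-16}\theta_j\ge t_*,\qquad\rho_j=N^3\sqrt{\tau_j}.$$
Choose a set $Z_j$ of $O(L^2/\rho_j^2)$ sites such that the boxes $\La(z,\rho_j/2)$, $z\in Z_j$, cover $\La(0,2L)$. Let $\Xi$ be the union of the boxes $\La(z,\rho_j)$ over all $j$ and all $z\in Z_j$ for which $E_T(z,\tau_j,\alpha)$ occurs.

There are at most $CmN^{12}e^m=o(e^{3N})$ pairs $(j,z)$. By Lemma \ref{L:low}(i), with probability $1-o(1)$ none of the boxes in $\Xi$ has $\eta_T\in A(z,\rho_j)$. Let $A_\Xi$ be the increasing event that $A(0,L)$ is realized by a path avoiding $\Xi$. Since $4\rho_j<L$, we get
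$$
\P(\eta_T\in A(0,L))\le\P(\eta_T\in A_\Xi)+o(1).
$$

{\em Step 2: comparison with a critical model.} Put $\tau'=\tau_m/2$ and $s'=\tau'e^{-m}N^{-20}$. The set $\Xi$ is $\F_{T-\tau'-s'}$-measurable. Condition on this $\sigma$-field, and apply Lemma \ref{L:comp} to $A_\Xi$ with density $1/2$, times $\tau',s'$ and $\La'=\La(0,3L)$.

We have $|\La'|/\tau'\le CN^{18}e^m$. Hence $|\La'|s'/\tau'^2\le CN^{-2}$, and the exit probability is $o(1)$ by Lemma \ref{L:exit}. The variables $V_{T-\tau',s'}(y)$ have mean $\alpha'\le\frac12-g/(2\sqrt n)$. By (\ref{logN}), Lemma \ref{L:conc} applies to them with $\kappa\le3m/n$. Therefore
$$
\frac n{\tau'}\sum_{y\in\La'}\E\big(V_{T-\tau',s'}(y)-\tfrac12\big)_+^2\le CmN^{18}e^{m}e^{-cg^2/m}\le CmN^{18}e^{m-cm/c_1^2}.
$$
Fix $c_1$ so small that $c/c_1^2\ge2$. The last bound is then $o(1)$, and so
$$
\P(\eta_T\in A_\Xi)\le\P(\omega\in A_\Xi)+o(1),
$$
where $\omega$ has law $\mu_{1/2,\tau'}$ and is {\em independent} of $\Xi$.

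{\em Step 3: cutting the crossings.} Construct $(\omega,S)$ independently of $\Xi$ by Lemma \ref{L:cut}, with $\eps=\eps_0/3$ and $r=N\sqrt{\tau'}\le\rho_m/2$. Then
$$
\P(\omega\in A_\Xi)\le\frac{\eps_0}3+M\sup_{y\in\La(0,2L)}\P(\La(y,r)\not\subset\Xi).
$$
For each $y$ and $j$, there is $z\in Z_j$ with $\La(y,r)\subset\La(z,\rho_j)$. By Lemma \ref{L:low}(ii) and (\ref{logN}),
$$
\P(\La(y,r)\not\subset\Xi)\le\P\Big(\min_{j\le m}V_{T,\theta_j}(y)\ge\alpha'-2\delta\sqrt{m/n}\Big)+CmN^{-3}.
$$
Apply Lemma \ref{L:clt}(i) at time $T$, along subsequences on which $\alpha'$ converges, and recall that $\log T\le n$. For a standard Brownian motion $B$, the right side is at most
$$\P\Big(\sqrt{\alpha_0/2}\,\min_{[0,1]}B\ge-2\delta\Big)+o(1)\le C\delta+o(1).$$
Choose $\delta$ with $CM\delta\le\eps_0/3$. The three steps give $\mu_{\alpha',T}(A(0,L))\le2\eps_0/3+o(1)$, which proves (S). \qed

\noindent{\bf Proof of Theorem \ref{T:window}.} Take $n=\log t$. By Proposition \ref{P:main} and Lemma \ref{L:exit}, each point is bad with probability at most $\eps_0+o(1)$. Now apply (\ref{peierls}), with $r/\ell\ge\log n$. \qed

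\subsection{Fluctuations of the interface}\label{S:fluct}

In this subsection $n=\log t$, $\rho=\sqrt{t/n}$, and $\eta_0$ is deterministic. Call a contour {\em long} if its diameter is at least $10\rho$. The cells on the two sides of a contour form an open path and a closed path. So if a long contour meets $\La(z,\rho/2)$, then both $A(z,\rho)$ and its analogue for closed paths occur. All of the estimates above also hold with the two opinions exchanged.

\begin{corollary}\label{C:far}
For each $q>0$ there is $C_q$ such that, for large $t$ and every $\eta_0$, if $|u_t(z)-\frac12|\ge C_q\log n/\sqrt n$, then a long contour of $\eta_t$ meets $\La(z,\rho/2)$ with probability at most $n^{-q}$.
\end{corollary}

\pf Say $u_t(z)<1/2$. Take $N=n$ and $\tau=tn^{-7}$, so that $N^3\sqrt\tau=\rho$. By (\ref{lip}), for $y\in\La(z,3\rho)$ the mean of $V_{t-\tau,s}(y)$ is at most $\alpha_*-\frac12C_q\log n/\sqrt n$. For large $C_q$, Lemma \ref{L:conc} gives $\E(V_{t-\tau,s}(y)-\alpha_*)_+^2\le n^{-q-9}$. Hence $E_t(z,\tau,\alpha_*)$ fails with probability $O(n^{-q-1})$. Conclude by Proposition \ref{P:main} and Lemma \ref{L:low}(i). \qed

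\begin{proposition}\label{P:near}
Let $t\to\infty$. Let the configuration $\eta_0$, the point $z_0$, the unit vector $e$ and the length $\lambda\in[c\rho,\rho(\log n)^3]$ depend on $t$. Suppose that, uniformly in $|y|\le(\log n)^2$,
\begin{equation}\label{profile}
u_t(z_0+y\lambda e)=\frac12-\frac y{\sqrt n}+o\Big(\sqrt{\frac{\log n}n}\Big).
\end{equation}
Put $\theta=t(\log n)^{60}/n$. Then with probability tending to $1$, every $y$ such that $|y|\le(\log n)^2$ and $z_0+y\lambda e$ lies on a long contour of $\eta_t$ satisfies
$$
y=\sqrt n\,\big(V_{t,\theta}(z_0)-u_t(z_0)\big)+o(\sqrt{\log n}),
$$
with a deterministic bound on the error.
\end{proposition}

\pf Take $N=(\log n)^6$ and $\tau=t/(nN^6)$, so that $\rho=N^3\sqrt\tau$ and $\theta=N^{16}\tau$. Cover the segment by at most $N$ boxes $\La(z,\rho/2)$ centered on it. Their centers lie within $N\rho$ of $z_0$, so Lemma \ref{L:grad} gives $\Var(V_{t,\theta}(z)-V_{t,\theta}(z_0))\le CN^{-8}/n$. By Chebyshev's inequality and (\ref{profile}), with probability $1-o(1)$, all the centers $z=z_0+y\lambda e$ satisfy
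$$
\sqrt n\,\big(V_{t,\theta}(z)-\tfrac12\big)=\sqrt n\,\big(V_{t,\theta}(z_0)-u_t(z_0)\big)-y+o(\sqrt{\log n}).
$$
Now use Proposition \ref{P:main} and both parts of Lemma \ref{L:low}, for each opinion. Outside an event of probability $O(N^{-2})$, every box that meets a long contour has
$$
\sqrt n\,\big|V_{t,\theta}(z)-\tfrac12\big|\le g_*+C_1\log N=o(\sqrt{\log n}).
$$
Since $y$ varies by $O(1)$ within a box, the proposition follows. \qed

\noindent{\bf Proof of Theorem \ref{T:half}.} Let $\Phi$ be the standard normal distribution function. By the Berry--Esseen theorem,
$$u_t(x,y)=\Phi\big(-y/(\sigma\sqrt t)\big)+O(t^{-1/2}).$$

For (i), cover the region $|x|\le\sqrt t$, $C\sqrt{t/n}\log n\le|y|\le n\sqrt t$ by $O(n^2)$ boxes of radius $\rho/2$. For large $C$, Corollary \ref{C:far} with $q=3$ shows that, with probability $1-o(1)$, $\Gamma(\eta_t)$ avoids them all. The mean number of sites with $|x|\le2\sqrt t$ and $|y|\ge n\sqrt t/2$ that do not have their initial opinion is $o(1)$. This proves (i).

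For (ii), condition (\ref{profile}) holds with $z_0=(x,0)$, $e=(0,1)$ and $\lambda=\sigma\sqrt{2\pi t/n}$. By (i) and translation invariance, with probability $1-o(1)$ all points of $\Gamma(\eta_t)$ on the vertical line through $z_0$ lie on the segment of Proposition \ref{P:near}. Therefore
$$
\frac{H_t^\pm(x)}{a_t}=2\sqrt{\frac n{\log n}}\,\big(V_{t,\theta}(z_0)-u_t(z_0)\big)+o(1)\quad\mbox{in probability}.
$$
Use this at each $(t_i,x_i)$, and apply Lemma \ref{L:clt}(ii) with $m=\log n$ and $u=1/2$. \qed

\subsection{The chordal interface}\label{S:chord}

Put $t=L^2$ and $n=\log t$. Let $(\eta_r)_{r\in\R}$ be the stationary process, and consider the interface of $\eta_0$. Let $h(z)$ be the harmonic measure in $D$, seen from $z$, of the arc frozen at 1. Mapping to the half-plane shows that
$$\gamma\cap D=\{h=1/2\},\qquad |\nabla h(z)|=\frac2{\pi\,{\rm crad}(z)}\quad\mbox{for }z\in\gamma\cap D.$$
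By duality, $h_L(x):=\P(\eta_0(x)=1)$ is the probability that the walk from $x$ leaves $LD$ at a frozen 1. We use three estimates.
\begin{itemize}
\item[{\bf(D1)}] $h_L(Lz)=h(z)+O(L^{-c})$, uniformly on compact subsets of $D$.
\item[{\bf(D2)}] If $w\ne a,b$ lies on the arc frozen at 0, then $h_L(x)\le C_w(1+|x-Lw|)/L$.
\item[{\bf(D3)}] If $\theta\in[tn^{-12},t]$ and ${\rm dist}(x,(LD)^c)\ge\sqrt\theta\log n$, then
$$
\P\big(|P_\theta\eta_{-\theta}(x)-h_L(x)|\ge y+n^{-1}\big)\le C\exp\Big(-\frac{cy^2n}{\log(t/\theta)+\log\log n}\Big)+n^{-5}.
$$
\end{itemize}
(D2) is the gambler's ruin estimate in a supporting half-plane at $w$. (D1) follows from the same estimate and the strong coupling of the walk with Brownian motion \cite[Chapter 7]{LL10}, under which the two exit points are within $\sqrt L$ of each other with probability $1-O(L^{-c})$.

For (D3), restart the process from a fixed state at time $-t(\log n)^2$. A lineage avoids the frozen sites for that long with probability at most $Ce^{-c(\log n)^2}$, so $P_\theta\eta_{-\theta}(x)$ changes by at most this much in $L^1$. Its mean is $P_\theta h_L(x)$, which is equally close to $h_L(x)$, because $h_L$ is harmonic in $LD$. Now apply Lemma \ref{L:conc}.

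\medskip
\noindent{\bf Proof of Theorem \ref{T:chord}.} Let $x$ be at distance $d\ge L^{1/3}$ from $(LD)^c$, and put $\theta=d^2/n^4$ and $\rho_x=\sqrt{\theta/\log\theta}$. By Lemma \ref{L:exit}, outside an event of probability $Ce^{-cn^2}$, the configuration $\eta_0$ agrees on $\La(x,\sqrt\theta)$ with the unfrozen voter model run from $\eta_{-\theta}$. Apply Corollary \ref{C:far} to that model, conditionally on $\eta_{-\theta}$. We obtain
\begin{equation}\label{box}
\P\big(\Gamma(\eta_0)\mbox{ meets }\La(x,\rho_x/2)\big)=O(n^{-4})
\end{equation}
in each of two cases:
\begin{itemize}
\item $\min\{h_L(x),1-h_L(x)\}=O(n^{-4})$, by Markov's inequality for $P_\theta\eta_{-\theta}(x)$;
\item $d\ge L/n^4$ and $|h_L(x)-\frac12|\ge c(\log n)^2/\sqrt n$, by (D3).
\end{itemize}

(i) Let $\beta_0$ be a polygonal crosscut of $D$ that lies in $\{h<1/2\}$ and has both endpoints in the interior of the arc frozen at 0. By convexity, the distance to $\partial D$ along its two end segments is comparable to the distance to the endpoint. The part of $L\beta_0$ at distance at least $L^{1/3}$ from the boundary can therefore be covered by $O(n^{7/2})$ boxes $\La(x,\rho_x/2)$. By (D1) and (D2), each satisfies (\ref{box}). By (D2), the mean number of open sites within a bounded distance of the remaining part is $O(L^{-1/3})$.

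Extend $L\beta_0$ to a closed curve through the region frozen at 0, around the part of $LD$ that it cuts off. With probability $1-o(1)$, the interface does not meet this curve, and hence does not enter its interior. The same holds for a crosscut $\beta_1$ in $\{h>1/2\}$. The two crosscuts can be chosen so that the region between them lies in any given neighborhood of $\gamma$. So $\Gamma_L$ lies in this neighborhood with probability $1-o(1)$.

Conversely, the interface separates the two far half-planes, since loops are crossed an even number of times. It must therefore meet every segment in $LD$ that joins $L\beta_0$ to $L\beta_1$. Such segments can be chosen arbitrarily close to any point of $\gamma$. This proves (i), and also shows that $I\cap\Gamma_L\ne\emptyset$ with probability $1-o(1)$.

(ii) Let $e$ be the unit vector in the direction of $-\nabla h(z)$, and put
$$
T=\frac t{(\log n)^4},\qquad n'=\log T,\qquad\lambda=\frac L{|\nabla h(z)|\sqrt{n'}}.
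$$
Let $I'$ be the segment $\{Lz+y\lambda e:|y|\le(\log n')^2\}$. On $LI\setminus I'$ we have $|h_L-\frac12|\ge c(\log n)^2/\sqrt n$, and this set is covered by $O(n^{5/2})$ boxes. By (\ref{box}), the interface avoids it with probability $1-o(1)$.

By Lemma \ref{L:exit}, with probability $1-o(1)$ the configuration $\eta_0$ agrees on $\La(Lz,\sqrt T)$ with the unfrozen model run for time $T$ from $\zeta:=\eta_{-T}$. By (D1) and (D3), at the two endpoints of $I'$ the difference $P_T\zeta-h(\cdot/L)$ is of order $\sqrt{\log\log n/n}$ in probability.

By the local limit theorem, $P_T\zeta$ is within $O(T^{-1/2})$ of a function whose second derivatives are $O(1/T)$. The same bound holds for the second derivatives of $h(\cdot/L)$ near $Lz$. So along $I'$, both functions are affine up to an error $O((\log n)^8/n)$. Hence (\ref{profile}) holds in probability for the initial state $\zeta$, with $T$ and $n'$ in place of $t$ and $n$.

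Conditionally on $\zeta$, apply Proposition \ref{P:near}, and then Lemma \ref{L:clt}(ii) with $m=\log n'$ and $u=1/2$. They give
$$
\frac{L}{\lambda\sqrt{\log n'}}\,(Y_L^-,Y_L^+)\Longrightarrow\frac12(Z,Z).
$$
Since $n'\sim2\log L$ and $1/|\nabla h(z)|=\frac\pi2{\rm crad}(z)$, this is the assertion of (ii). \qed

\end{document}
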